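\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vp}{\varphi}

\title[Non-uniqueness for isentropic Euler]{Non-uniqueness of vacuum-free Lax shock solutions near Riemann data for the isentropic Euler equations with any $\gamma\ge1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that bounded entropy solutions of the one-dimensional isentropic Euler equations are not determined by their initial data, for $\gamma=3$ and for every other exponent $\gamma\ge1$. We construct data, arbitrarily close in $L^\infty$ to Riemann data of large Mach number, from which a continuum of solutions emanates. Each solution stays away from vacuum, is $C^1$ outside two Lax shocks, and satisfies every convex entropy inequality. Consequently, no trace or regularity condition imposed at positive times, short of excluding such classical solutions, can give uniqueness for large bounded data. The proof uses a resonant instability of the sound waves trapped between two strong shocks.
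\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We consider the isentropic Euler equations
\begin{equation}\label{eq:euler}
\rho_t+(\rho u)_x=0,\qquad (\rho u)_t+\Big(\rho u^2+\frac{\rho^\gamma}{\gamma}\Big)_x=0,\qquad \gamma\ge1 .
\end{equation}
Any other constant in front of $\rho^\gamma$ can be reached by rescaling $t$ and $u$. By an \emph{entropy solution} we mean a weak solution with $\mathcal E_t+\mathcal Q_x\le0$ for every $C^1$ entropy pair $(\mathcal E,\mathcal Q)$ on $\{\rho>0\}$ such that $\mathcal E$ is convex in $(\rho,\rho u)$.

For $\gamma>1$ and arbitrary bounded data, compensated compactness produces global bounded solutions satisfying the convex weak entropy inequalities \cite{DiPerna,LPT,LPS}. The method gives no information on uniqueness. The known uniqueness theorems concern perturbative regimes: small $BV$ solutions, even among bounded competitors with suitable traces \cite{CKV}; small $BV$ perturbations of large Riemann data \cite{BC,LT}; and the small $L^\infty$ solutions of Glimm and Lax \cite{GL} under mild extra assumptions \cite{BMV,CFK}.

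One route towards a general theorem is to show that the entropy inequalities force enough regularity. For $\gamma=3$, Golding \cite{Golding} proved that all bounded entropy solutions have traces on Lipschitz curves and, away from vacuum, semicontinuous Riemann invariants. He presented this as evidence for uniqueness, at least for small $BV$ data. Further regularity results appear in \cite{AMT,Talamini}.

The counterexamples we know of leave this route open. Those of \cite{CDK} are two-dimensional. The example of \cite{BS} is a specially built $3\times3$ system, and the continuous solutions of \cite{CVY} are not known to satisfy an entropy inequality. The closest result is due to Krupa \cite{Krupa}, who applied convex integration to a $p$-system with a specially chosen pressure. That system is not genuinely nonlinear, one entropy inequality is imposed, and the additional solutions lack traces.

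\subsection{Non-uniqueness with Lax Shocks}

We show that uniqueness fails for \eqref{eq:euler} itself, within the following classical class.

\begin{definition}[Two-Shock Solution]\label{def:two}
A weak solution $U=(\rho,u)$ on $[0,1]\times\R$ is a \emph{two-shock solution} if it takes values in a compact subset of $\{\rho>0\}$, attains its initial data in $L^1_{loc}$, and has the following structure. There is a positive $X\in C^1((0,1])$ with $X(0^+)=0$ such that, for $t>0$, $U$ is $C^1$ up to the boundary in each of the three regions cut out by $x=\pm X(t)$, and these curves are Lax shocks of the first and second family.
\end{definition}

Every two-shock solution is an entropy solution; see Lemma \ref{lem:entropy}.

\begin{theorem}\label{thm:main}
Let $\gamma\ge1$ and $\delta>0$. For every sufficiently large $M$ there are $\lambda>1$ and initial data $U_0=(\rho_0,u_0)$, real analytic on $\R\setminus\{0\}$, with $U_0(\lambda x)=U_0(x)$ and
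\begin{equation}\label{eq:close}
\|\rho_0-1\|_{L^\infty}+\|u_0+M\operatorname{sgn}x\|_{L^\infty}\le\delta,
\end{equation}
for which \eqref{eq:euler} has a family $(U^r)_{|r|\le1}$ of two-shock solutions. If $r\ne r'$, then $U^r\neq U^{r'}$ on every strip $(0,\tau)\times\R$. All the $U^r$ take values in one compact subset of $\{\rho>0\}$, and off the shocks
\begin{equation}\label{eq:grad}
|\nabla_{t,x}U^r|\le \frac{K}{t+|x|}
\end{equation}
with $K$ independent of $r$.
\end{theorem}

\begin{remark}
Theorem \ref{thm:main} solves Open Problem 6 of Bressan \cite{Bressan}, which asks for two entropy solutions with the same bounded data, for polytropic gas dynamics. Combined with \cite{CKV}, it also answers a question in \cite{Krupa}: for one system, some data give uniqueness and others do not, although the competing solutions are equally regular at positive times. Indeed, $U^r(t,\cdot)$ has one-sided limits everywhere for $t>0$. Hence $U^r$ has the trace property of \cite{CKV}, which is called the uniform trace property in \cite{Golding}.
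\end{remark}

\begin{remark}
The data are only logarithmically worse than $BV$. By \eqref{eq:grad}, the variation of $U^r(t,\cdot)$ on a bounded interval is $O(1+|\log t|)$. Moreover $U_0\in W^{s,1}_{loc}$ for all $s<1$, and $U^r(t)-U_0=O(t|\log t|)$ in $L^1_{loc}$ as $t\to0$. These bounds are stronger than the regularity hypotheses of \cite{BMV,CFK}, so the smallness hypothesis in those theorems cannot be removed.
\end{remark}

\begin{remark}
This is a large-data result: in our construction $M\to\infty$ as $\delta\to0$. It does not contradict the conjecture in \cite{Golding} for small $BV$ data, and we do not address that conjecture. For $\gamma>1$, the existence theory cited above continues each $U^r$ beyond $t=1$, but we claim neither regularity nor a lower density bound for the continuation.
\end{remark}

\subsection{Failure of Continuous Dependence}

One might hope to single out a solution by approximating the data. This is impossible.

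\begin{corollary}\label{cor}
For every $\gamma\ge1$ there are two sequences of piecewise $C^1$, locally $BV$ data, with values in a fixed compact subset of $\{\rho>0\}$ and the same $L^1_{loc}$ limit, which have piecewise $C^1$ entropy solutions on $[0,\frac12]\times\R$ converging to different limits.
\end{corollary}

\begin{proof}
Take the solutions $U^0(\cdot+\frac1n,\cdot)$ and $U^1(\cdot+\frac1n,\cdot)$, $n\ge2$.
\end{proof}

Thus no solution map that agrees with classical shock solutions is continuous in $L^1_{loc}$ on all bounded sets of vacuum-free data.

\subsection{Proof Overview}

Two fast streams colliding head-on create a thin, dense layer between two strong shocks. Sound is reflected almost perfectly by these shocks, as observed in \cite{BCZ}. During one crossing of the layer, the size of the whole picture grows only by a factor $e^{\eps}$, where $\eps\to0$ as $M\to\infty$. A small ripple in the incoming density therefore acts as a nearly periodic force on a nearly closed acoustic cavity.

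In Section \ref{sec:background} we construct a discretely self-similar solution whose layer carries a standing wave of amplitude $\eta$, slightly detuned from resonance. We prescribe the layer first and recover the initial data from it.

In Section \ref{sec:linear} we show that this wave is unstable, like the middle branch of a forced Duffing oscillator. A perturbation grows by $e^{\mu}$ per crossing, with $\mu$ of order $\eta^2$ uniformly in $\eps$. When $\eps<\mu$, it is negligible relative to the layer as $t\to0$.

In Section \ref{sec:nonlinear} we turn the perturbation into exact solutions, using a power series in the spirit of Poincar\'e's construction of unstable manifolds. Characteristic coordinates prevent any loss of derivatives. The principle that an unstable self-similar solution yields non-uniqueness is borrowed from incompressible fluid mechanics \cite{JS,Vishik,ABC}.

\section{Preliminaries}

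\subsection{Lagrangian Coordinates and Shocks}

We use the specific volume $v=1/\rho$ and the mass coordinate $y$. Away from vacuum, \eqref{eq:euler} is equivalent \cite{Wagner} to
\begin{equation}\label{eq:p}
v_t-u_y=0,\qquad u_t+p_y=0,\qquad p=v^{-\gamma}/\gamma .
\end{equation}
Our solutions have $v$ even and $u$ odd in $y$. We therefore work on $y\ge0$, with $u=0$ on $y=0$. Put
\[
C=v^{-(\gamma+1)/2},\qquad h=\int_v^1C(v')\,dv',\qquad C=e^{2\vp(h)} .
\]
For $C^1$ solutions, $h\pm u$ is constant along $dy/dt=\pm C$. Differentiation gives
\begin{equation}\label{eq:phi}
\vp(0)=0,\qquad \vp'(0)=\frac{\gamma+1}4,\qquad \vp''(0)=-\frac{\gamma^2-1}{8}.
\end{equation}

A 2-shock of speed $j>0$, with the state $(v,u)$ behind it and $(v_+,u_+)$ ahead, satisfies
\begin{equation}\label{eq:RH}
u-u_+=j(v_+-v),\qquad p-p_+=j(u-u_+).
\end{equation}
It is a Lax shock if $v<v_+$, and then $C_+<j<C$. With the state ahead held fixed, \eqref{eq:RH} gives $du/dv=-(C^2+j^2)/(2j)$, so $d(h\pm u)/dv=\mp(C\pm j)^2/(2j)$. Near a given Lax shock, $h-u$ and $j$ are therefore analytic functions of $(h+u,v_+,u_+)$, and
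\begin{equation}\label{eq:refl}
\frac{\partial(h-u)}{\partial(h+u)}=-q^2,\qquad q:=\frac{C-j}{C+j}.
\end{equation}

\subsection{Layers in Characteristic Coordinates}

Let $S=\{(\alpha,\beta):0\le\alpha-\beta\le1\}$. We call $\{\alpha=\beta\}$ the \emph{wall} and $\{(s,s-1):s\in\R\}$ the \emph{edge}. Given a function $c$ that is small in $C^1$, define $h$ and $u$ on $S$ by
\[
h-u=c(\alpha),\qquad h+u=c(\beta).
\]
Then $C$ and $\vp$ are functions on $S$, with $\vp_\alpha=\frac12\vp'(h)c'(\alpha)$ and $\vp_\beta=\frac12\vp'(h)c'(\beta)$. Given also a continuous function $a$, let $A,B$ solve
\begin{equation}\label{eq:AB}
\begin{gathered}
A(\alpha,\beta)=a(\alpha)-\int_{\alpha-1}^{\beta}H(\alpha,\beta')\,d\beta',\qquad
B(\alpha,\beta)=A(\beta,\beta)-\int_\beta^\alpha H(\alpha',\beta)\,d\alpha',\\
H=\vp_\beta A+\vp_\alpha B .
\end{gathered}
\end{equation}
Since $c'$ is small, this system is solved by a Neumann series in each of the function spaces used below. The solution at $(\alpha,\beta)$ involves $c$ and $a$ only at arguments $\le\alpha$. We call it the \emph{layer} generated by $(c,a)$, and we write $b(s)=B(s,s-1)$.

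Because $A_\beta=B_\alpha=-H$, the forms
\[
dt=A\,d\alpha+B\,d\beta,\qquad dy=CA\,d\alpha-CB\,d\beta
\]
are closed. Since $A=B$ on the wall, we may take $y=0$ there. Suppose $A,B>0$. Then the level curves of $t$ cross $S$ and $y$ is monotone on them, so $(t,y)$ is a $C^1$ change of variables. Its coordinate lines are characteristics, and $(v,u)$ is a $C^1$ solution of \eqref{eq:p} with $u=0$ on $y=0$. The edge becomes a curve $(T(s),Y(s))$ with
\begin{equation}\label{eq:edge}
T'=a+b,\qquad Y'=C(a-b).
\end{equation}
This curve has speed $j$ exactly when $(C-j)a=(C+j)b$, that is, when $b=qa$.

Write $f_-(s)=f(s-1)$. We integrate $(e^\vp A)_\beta=-e^\vp\vp_\alpha B$ from the edge to the wall, and then $(e^\vp B)_\alpha=-e^\vp\vp_\beta A$ back to the edge. This gives
\begin{equation}\label{eq:b}
e^{\vp}b=e^{\vp_-}a_--c_-'\,\Theta,
\end{equation}
where $\vp$ is evaluated on the edge and
\[
\Theta(s)=\frac12\int_{s-2}^{s-1}\big(\vp'(h)e^\vp B\big)(s-1,\beta)\,d\beta+\frac12\int_{s-1}^{s}\big(\vp'(h)e^\vp A\big)(\alpha,s-1)\,d\alpha .
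\]

\subsection{Notation}

\begin{itemize}
\item There are two small parameters, $\eta>0$ and $\zeta\ge0$. We fix $\eta$ first and then $\zeta$. We set
\[
\theta=\frac{3\gamma-1}{2\pi(\gamma+1)},\qquad \omega=\pi-\theta\eta^2,\qquad L=\frac{2\pi}\omega,\qquad F(s)=2\cos\omega s .
\]
\item A function has \emph{exponent} $w$ if shifting all of its arguments by $L$ multiplies it by $e^{wL}$.
\item In identities between functions of $s$, functions on $S$ are evaluated on the edge.
\item In Sections \ref{sec:background} and \ref{sec:linear}, $K$ denotes constants depending only on $\gamma$.
\end{itemize}

\section{A Discretely Self-Similar Solution}\label{sec:background}

\begin{proposition}\label{prop:background}
For all small $\eta>0$ and $\zeta\ge0$ there are $\eps\ge0$ and a real analytic $L$-periodic function $c$ with the following properties. The layer generated by $c$ and $a=\frac12e^{\eps s}(1+\eta\cos\omega s)$ has $A,B>0$, and its edge speed $j$ is $L$-periodic. Moreover:
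\begin{enumerate}
\item[(i)] $\|c\|_{C^1}\le K(\eta+\zeta)$, and both $\eps$ and $j$ lie in $[\zeta/K,K\zeta]$. For fixed $\eta$, the functions $c$ and $j$ converge in every $C^k$, as $\zeta\to0$, to those for $\zeta=0$.
\item[(ii)] If $\zeta=0$, then $\vp_\alpha-\vp_\beta=\eta F+O(\eta^3)$ on the edge, and on $S$
\[
V:=\vp_{\alpha\beta}+\vp_\alpha\vp_\beta=\eta^2\varpi F(\alpha)F(\beta)+O(\eta^3),\qquad \varpi=\frac{3-\gamma}{4(\gamma+1)} .
\]
\item[(iii)] If $\zeta>0$, normalize $t\to0$ as $\alpha\to-\infty$, and put $\lambda=e^{\eps L}$. There is a real analytic solution $(v_+,u_+)$ of \eqref{eq:p}, invariant under $(t,y)\mapsto\lambda(t,y)$, which is joined to the layer by a Lax 2-shock along the edge. It is defined to the right of the edge, down to $t=0$, and in a conical neighborhood of the edge. It satisfies
\[
u_+=h(v_+)-1/\zeta,\qquad |\zeta^2v_+/\gamma-1|\le K\eta+o(1)\quad\text{as }\zeta\to0 .
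\]
\end{enumerate}
\end{proposition}

\noindent\underline{\textbf{Step 1: The shock speed}}

\smallskip
Given a state $(h,u)$ near $(0,0)$, we seek a state ahead with $u_+=h(v_+)-1/\zeta$. For $\nu=\zeta^2v_+$, the conditions \eqref{eq:RH} become
\[
\nu=\zeta^2v+\frac{\big(1+\zeta u-\zeta h(\nu/\zeta^2)\big)^2}{p(v)-p(\nu/\zeta^2)},\qquad
j=\zeta\,\frac{p(v)-p(\nu/\zeta^2)}{1+\zeta u-\zeta h(\nu/\zeta^2)} .
\]
As $\zeta\to0$, the right side of the first equation tends to $1/p(v)$, uniformly for $(h,u,\nu)$ in a complex neighborhood of $(0,0,\gamma)$. Hence there are holomorphic solutions $\nu=\nu_\zeta(h,u)$ and $j=J_\zeta(h,u)$ on a fixed neighborhood of $(0,0)$, with
\begin{equation}\label{eq:J}
\nu_\zeta\to1/p(v),\qquad J_\zeta/\zeta\to p(v)
\end{equation}
uniformly. We set $J_0=0$.

\medskip
\noindent\underline{\textbf{Step 2: The layer}}

\smallskip
For the moment let $\omega\in[3,\pi]$ be independent of $\eta$. Let $\mathcal W$ be the Banach algebra of real functions $\sum f_ne^{in\omega s}$ with norm $\sum|f_n|e^{|n|}$. Let $\mathcal W^1_0$ consist of the mean-zero functions with derivative in $\mathcal W$. After factoring out $e^{\eps\alpha}$, we solve \eqref{eq:AB} in the continuous functions of $\alpha-\beta\in[0,1]$ with values in $\mathcal W$. Thus
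\[
\Phi(c,\eps)=e^{-\eps s}\big[(C-J_\zeta)a-(C+J_\zeta)b\big]
\]
is an analytic map from a neighborhood of $0$ in $\mathcal W^1_0\times\R$ to $\mathcal W$. It depends analytically on $\eta$, its dependence on $\zeta$ is $O(\zeta)$, and all bounds are uniform in $\omega$.

At $(c,\eps,\eta,\zeta)=0$ we have $A=B=\frac12$ and $\Theta=\frac12\vp'(0)$. By \eqref{eq:b}, the linear part of $\Phi$ in $(c,\eps,\eta)$ is
\begin{equation}\label{eq:linPhi}
\frac\eps2+\frac{\vp'(0)}4\big(c(s)-c(s-2)+2c'(s-1)\big)+\frac\eta2\big(\cos\omega s-\cos\omega(s-1)\big).
\end{equation}
The middle term has Fourier multiplier $\frac i2\vp'(0)e^{-in\omega}(n\omega+\sin n\omega)$, and $|n\omega+\sin n\omega|\ge2|n|$. So the derivative in $(c,\eps)$ has a uniformly bounded inverse. The implicit function theorem gives a solution of $\Phi=0$ with $\|c\|_{\mathcal W^1_0}+|\eps|\le K(\eta+\zeta)$, continuous in $\zeta$ at $0$. Its edge speed is $j=J_\zeta(h,u)$, and $e^{-\eps\alpha}A$ and $e^{-\eps\alpha}B$ are close to $\frac12$.

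The function $Y(s)=\int_{s-1}^s(CA)(\alpha,s-1)\,d\alpha$ has exponent $\eps$ and is comparable to $a+b$. Since $Y'=j(a+b)$,
\[
\eps L=\int_0^L\frac{j(a+b)}{Y}\,ds .
\]
Together with \eqref{eq:J}, this proves (i).

For $\zeta=0$ we have $\eps=0$, and $c=\eta f+\eta^2g+O(\eta^3)$ in $C^1$, uniformly in $\omega$. By translation invariance, $f$ contains only the modes $n=\pm1$, and $g$ only the modes $n=\pm2$. Now take $\omega=\pi-\theta\eta^2$. Then $f+f_-$ and $g-g_-$ are $O(\eta^2)$ in $C^1$, and \eqref{eq:linPhi} gives $\vp'(0)f'=F+O(\eta^2)$. On the edge it follows that $h=O(\eta^2)$ and
\[
\vp_\alpha-\vp_\beta=\tfrac12\vp'(h)(c'-c_-')=\eta F+O(\eta^3).
\]
Finally $V=\frac14(\vp''+\vp'^2)(h)\,c'(\alpha)c'(\beta)$, and \eqref{eq:phi} gives $(\vp''+\vp'^2)/(4\vp'^2)=\varpi$ at $h=0$. This proves (ii).

\medskip
\noindent\underline{\textbf{Step 3: The incoming flow}}

\smallskip
Let $\zeta>0$. Step 1 gives a periodic analytic state $(v_+,u_+)(s)$ ahead of the edge, with $v<v_+$ and with $h(v_+)-u_+$ constant. We extend it as a simple wave, constant on the lines
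\[
y=\mathcal Y(s,t):=Y(s)+C_+(s)\big(t-T(s)\big),\qquad 0\le t\le2T(s).
\]
By \eqref{eq:J} and (i), we have $C_+\le K\zeta^{\gamma+1}\le K\zeta^2$ and $|C_+'|\le K(\eta+\zeta)\zeta^2$. Also $T\le KT'/\eps\le KT'/\zeta$. Therefore
\[
\partial_s\mathcal Y=(j-C_+)T'+C_+'(t-T)\ge\Big(\frac\zeta K-K\zeta^2-K(\eta+\zeta)\zeta\Big)T'>0 .
\]
So the lines do not cross. The function $\mathcal Y(\cdot,0)$ is increasing and has exponent $\eps$, so it maps $\R$ onto $(0,\infty)$. For $t>0$, the range of $\mathcal Y(\cdot,t)$ is a half-line containing the position of the edge in its interior. Since $T$ and $Y$ have exponent $\eps$, the simple wave is invariant under dilation by $\lambda$. The bound on $v_+$ follows from \eqref{eq:J} and (i). This proves Proposition \ref{prop:background}. \qed

\section{Linear Instability}\label{sec:linear}

In the next proposition, $Q$ and $P$ are the primitives in $y$ of the perturbations of $v$ and $u$. Lemma \ref{lem:kernel} will show that \eqref{eq:PQ} is the linearized two-shock problem.

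\begin{proposition}\label{prop:linear}
Let $\eta>0$ be small, and then let $\zeta>0$ be small. There are $\mu>\eps$ and smooth real functions $P$ and $Q\not\equiv0$ on $S$, of exponent $\mu$, such that
\begin{equation}\label{eq:PQ}
P_\alpha=CQ_\alpha,\quad P_\beta=-CQ_\beta,\qquad Q=0\text{ on the wall},\qquad P+jQ=0\text{ on the edge}.
\end{equation}
\end{proposition}

\noindent\underline{\textbf{Step 1: Reduction to a delay equation}}

\smallskip
Let $\psi$ have exponent $\mu\in(0,1]$, and let $W$ be its primitive of the same exponent. Let $R$ solve the Volterra equation
\begin{equation}\label{eq:R}
R(\alpha,\beta)=W(\alpha)-W(\beta)-\iint_{\beta\le\beta'\le\alpha'\le\alpha}VR\;d\alpha'd\beta' .
\end{equation}
Then $R_{\alpha\beta}=VR$, and on the wall $R=0$ and $R_\alpha=\psi$. Hence $Q=e^{-\vp}R$ satisfies $(CQ_\alpha)_\beta+(CQ_\beta)_\alpha=0$. There is thus a unique $P$ of exponent $\mu$ satisfying the first two equations of \eqref{eq:PQ}.

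On the edge, $P+jQ$ has positive exponent, so it vanishes if its derivative does. That derivative is $(C+j)Q_\alpha-(C-j)Q_\beta+j'Q$. Setting $G=\vp_\alpha-q\vp_\beta-j'/(C+j)$, the edge condition becomes $R_\alpha-qR_\beta=GR$. By \eqref{eq:R}, this reads
\begin{equation}\label{eq:delay}
\psi+q\psi_-=G\,R(s,s-1)+\int_{s-1}^s(VR)(s,\beta)\,d\beta+q\int_{s-1}^s(VR)(\alpha,s-1)\,d\alpha .
\end{equation}

Write $\psi=e^{\mu s}\sum\psi_ne^{in\omega s}$, and let $H^m$ be the space of real $\psi$ with $\sum(1+n^2)^m|\psi_n|^2<\infty$. We identify these spaces for different $\mu$ and $\omega$ through the coefficients $\psi_n$. The maps $\psi\mapsto W-W(\cdot-\sigma)$ are bounded from $H^{m-1}$ to $H^m$, uniformly in $\sigma\in[0,1]$ and $\mu$. So for $m\ge0$ the right side of \eqref{eq:delay} maps $H^{m-1}$ to $H^m$. The left side is invertible on every $H^m$ by a Neumann series, because $q$ is smooth, $0<q\le1$, and $\mu>0$. Every $H^{-1}$ solution is therefore smooth, and it suffices to find a nonzero solution in $H^{-1}$.

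\medskip
\noindent\underline{\textbf{Step 2: The case $\zeta=0$}}

\smallskip
Now $q=1$ and $j=0$. Put $\mu=\kappa\eta^2$ with $\kappa\in[\theta/2,2\theta]$. All estimates below are uniform in $\kappa$. By Proposition \ref{prop:background}(ii), equation \eqref{eq:delay} has the form
\begin{equation}\label{eq:expanded}
D\psi=\eta FI\psi+\eta^2\mathcal K\psi+\eta^3E\psi .
\end{equation}
Here $D\psi=\psi+\psi_-$, $I\psi=W-W_-$, and
\[
\mathcal K\psi=\varpi F(s)\int_{s-1}^sF(\beta)\big(W(s)-W(\beta)\big)d\beta+\varpi F(s-1)\int_{s-1}^sF(\alpha)\big(W(\alpha)-W(s-1)\big)d\alpha .
\]
The operators $I$, $\mathcal K$ and $E$ are bounded from $H^{-1}$ to $H^0$, uniformly in $\eta$.

The operator $D$ has multiplier
\[
d_n=1+(-1)^ne^{-\eta^2(\kappa-in\theta)},\qquad |d_n|\ge\eta^2/K .
\]
For even $n$ we have $|d_n|\ge1$ if $|n|\theta\eta^2\le\pi/2$, and $|d_n|\ge\eta^2/K\ge1/(K|n|)$ otherwise. So on even modes, $D^{-1}$ is uniformly bounded from $H^0$ to $H^{-1}$. For each odd $n$, we have $\eta^2/d_n\to(\kappa-in\theta)^{-1}$ as $\eta\to0$.

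Split $\psi=\psi^o+\eta\psi^e$ into odd and even modes. The operator $FI$ exchanges parity, while $D$ and $\mathcal K$ preserve it. Thus \eqref{eq:expanded} is equivalent to
\[
\psi^e=D^{-1}FI\psi^o+O(\eta^2),\qquad \psi^o=\eta^2D^{-1}\big(FI\psi^e+\mathcal K\psi^o\big)+O(\eta),
\]
where the errors are linear in $(\psi^o,\psi^e)$ and are measured in operator norm on $H^{-1}$. Solving the first equation for $\psi^e$ leaves
\begin{equation}\label{eq:T}
\psi^o=\mathcal T_\eta\psi^o,\qquad \mathcal T_\eta=\eta^2D^{-1}\big(FID^{-1}FI+\mathcal K\big)+O(\eta).
\end{equation}
The operator in parentheses is uniformly bounded from $H^{-1}$ to $H^0$. Its matrix has bandwidth two, and each entry converges to its value at $\mu=0$, $\omega=\pi$. The multipliers $\eta^2/d_n$ are bounded and converge, and $H^0$ embeds compactly in $H^{-1}$. Hence $\mathcal T_\eta$ converges in operator norm to a limit $\mathcal T_0$.

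To compute $\mathcal T_0$, take $\mu=0$, $\omega=\pi$ and $\psi$ with odd modes only, so that $W_-=-W$ and $F_-=-F$. Then $FW$ is $1$-periodic, with mean
\[
\mathfrak m(\psi)=\int_0^1FW\,ds=\frac{\psi_1-\psi_{-1}}{i\pi}.
\]
We find $D^{-1}FI\psi=FW$, and so $FID^{-1}FI\psi=\mathfrak m(\psi)F$. In $\mathcal K\psi$ the terms containing $W(s)\int_{s-1}^sF$ cancel, leaving $\mathcal K\psi=-2\varpi\,\mathfrak m(\psi)F$. Since $1-2\varpi=\pi\theta$, the limit has rank one:
\[
\mathcal T_0\psi=\mathfrak m(\psi)\,\mathbf e,\qquad \mathbf e=\pi\theta\sum_{n=\pm1}\frac{e^{in\pi s}}{\kappa-in\theta},\qquad \mathfrak m(\mathbf e)=\frac{2\theta^2}{\kappa^2+\theta^2}.
\]
Write $\mathcal T_\eta=\mathcal T_0+\mathcal S$, where $\mathcal S$ is small. The number $\mathfrak m\big((1-\mathcal S)^{-1}\mathbf e\big)$ is real and continuous in $\kappa$. It is close to $8/5$ at $\kappa=\theta/2$ and close to $2/5$ at $\kappa=2\theta$, so it equals $1$ for some $\kappa$. For this $\kappa$, $\psi^o=(1-\mathcal S)^{-1}\mathbf e$ is a nonzero solution of \eqref{eq:T}.

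\medskip
\noindent\underline{\textbf{Step 3: The case $\zeta>0$}}

\smallskip
Fix $\eta$ so small that Step 2 applies. By Proposition \ref{prop:background}(i), the operators in \eqref{eq:delay} converge in norm on $H^{-1}$ as $\zeta\to0$, uniformly in $\kappa$. For small $\zeta$ we may therefore eliminate $\psi^e$ in the same way, and $\mathcal S$ changes by an arbitrarily small amount. The same sign change gives a solution with $\mu\ge\theta\eta^2/2$. Since $\eps\le K\zeta$, we have $\mu>\eps$ for small $\zeta$. This proves Proposition \ref{prop:linear}. \qed

\section{Nonlinear Solutions}\label{sec:nonlinear}

Fix $\eta$ and $\zeta>0$ as in Proposition \ref{prop:linear}. From now on, constants may depend on them. We keep the incoming flow of Proposition \ref{prop:background}(iii) fixed and look for other layers that fit it.

Consider the shock whose state ahead is $(v_+,u_+)(t,y)$ and whose state behind has $h+u=\sigma$. Let $\mathcal C(\sigma,t,y)$ and $\mathcal J(\sigma,t,y)$ be its values of $h-u$ and $j$. These functions are analytic near the curve $s\mapsto(c_-,T,Y)$ and are invariant under $(t,y)\mapsto\lambda(t,y)$. A layer is joined to the incoming flow by a shock when
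\begin{equation}\label{eq:N}
c-\mathcal C(c_-,T,Y)=0,\qquad (C-\mathcal J)\,a-(C+\mathcal J)\,b=0 .
\end{equation}
Here $\mathcal J=\mathcal J(c_-,T,Y)$, and $T,Y$ are the integrals of \eqref{eq:edge} from $-\infty$. We regard \eqref{eq:N} as a system for $(c,a)$. The pair from Section \ref{sec:background}, which we call the \emph{background}, is one solution.

Let $X_w$ be the space of continuous functions of exponent $w$, with norm $\|f\|=\sup|e^{-ws}f|$. Let $X^1_w$ consist of those with $f'\in X_w$, with norm $\|f\|+\|f'\|$. Dots denote variations. The linearization of \eqref{eq:N} at the background is a bounded operator
\[
\mathcal L_w:\ (\dot c,\dot a)\in X^1_w\times X_{w+\eps}\longrightarrow X^1_w\times X_{w+\eps}.
\]

\medskip
\noindent\underline{\textbf{Step 1: The linearized operator}}

\begin{lemma}\label{lem:fredholm}
For $w>0$, the operator $\mathcal L_w$ is Fredholm of index zero. For large $w$ it is invertible, with a bound independent of $w$.
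\end{lemma}

\begin{proof}
Differentiation is an isomorphism from $X^1_w$ to $X_w$. We may thus use $(\dot c',\dot a)$ as unknowns and differentiate the first equation. The functions $\dot c$, $\dot T$ and $\dot Y$ depend compactly on the unknowns. So does $\dot\Theta$: by \eqref{eq:AB}, the functions $\dot A$, $\dot B$, $\dot A_\beta$ and $\dot B_\alpha$ are locally bounded in terms of the unknowns, and hence so is the Lipschitz norm of $\dot\Theta$.

Put $k_0=e^{\vp_--\vp}$ and $k_1=-e^{-\vp}\Theta$. By \eqref{eq:b}, modulo compact operators, $\dot b=k_0\dot a_-+k_1\dot c'_-$, and the second equation is $(C+j)(q\dot a-\dot b)$. We use this row to replace $\dot b$ by $q\dot a$ in the first row. By \eqref{eq:refl}, the two rows become
\begin{equation}\label{eq:rows}
\dot c'+q^2\dot c_-'-\Lambda\dot a,\qquad q\dot a-k_0\dot a_--k_1\dot c'_-,
\end{equation}
where $\Lambda=(1+q)\mathcal C_t+C(1-q)\mathcal C_y$.

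Both rows vanish when $(\dot c',\dot a)$ is replaced by the background pair $(c',a)$. For the first, differentiate the first equation of \eqref{eq:N}. For the second, use \eqref{eq:b} and $b=qa$. We therefore substitute $\dot a=a\ell$ and $\dot c'=c'\ell+n$, with $\ell,n\in X_w$. Then \eqref{eq:rows} becomes
\[
n+q^2n_--q^2c'_-(\ell-\ell_-),\qquad b(\ell-\ell_-)-k_1n_- .
\]
Add $q^2c'_-/b$ times the second row to the first, and multiply by $e^\vp a$. Since $b-k_1c_-'=k_0a_-$, the result is $N+qN_-$, where $N=e^\vp an$. The maps $N\mapsto N+qN_-$ and $\ell\mapsto\ell-\ell_-$ are invertible, because $w>0$ and $0<q<1$. So $\mathcal L_w$ is a compact perturbation of an invertible operator.

For large $w$, an integration gains a factor $1/w$, and a unit delay gains a factor $e^{-w}$. The bounds for $\dot A$ and $\dot B$ are uniform in $w$, because \eqref{eq:AB} involves only earlier values of $\alpha$. Hence $\dot c$, $\dot T$, $\dot Y$, $\dot\Theta$ and $\dot b$ are all $O(1/w)$. Up to an error $O(1/w)$, the operator is the triangular map
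\[
(\dot c',\dot a)\mapsto\big(\dot c'-(\mathcal C_t+C\mathcal C_y)\dot a,\ (C-j)\dot a\big),
\]
whose inverse is bounded independently of $w$.
\end{proof}

\noindent\underline{\textbf{Step 2: The unstable mode}}

\begin{lemma}\label{lem:kernel}
The operator $\mathcal L_{\mu-\eps}$ has a nontrivial kernel.
\end{lemma}

\begin{proof}
In the variables $(t,y)$, \eqref{eq:PQ} gives $P_y=Q_t$ and $P_t=C^2Q_y$. So $(\dot v,\dot u)=(Q_y,Q_t)$ solves the linearization of \eqref{eq:p} in the layer, with $\dot u=0$ on $y=0$.

On the shock put $\xi=Q/(v_+-v)$, and let $[\,\cdot\,]$ denote the value behind minus the value ahead. By \eqref{eq:RH} and \eqref{eq:PQ}, we have $Q+\xi[v]=0$ and $P+\xi[u]=0$. Differentiating along the shock gives
\[
\frac{d\xi}{dt}[v]+j\big(\dot v+\xi[v_y]\big)+\dot u+\xi[u_y]=0,\qquad
\frac{d\xi}{dt}[u]+j\big(\dot u+\xi[u_y]\big)-\dot p-\xi[p_y]=0 .
\]
These are the linearized Rankine--Hugoniot conditions for a shock displaced by $\xi$ in $y$, with the incoming flow unchanged.

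It remains to pass to characteristic coordinates. Put $\dot C=(dC/dv)\dot v$. We seek $\hat\alpha,\hat\beta$ on $S$, of exponent $\mu-\eps$, with
\[
\hat\alpha_\beta=-\frac{B\dot C}{2CA},\qquad \hat\beta_\alpha=-\frac{A\dot C}{2CB},\qquad
\hat\alpha=\hat\beta\text{ on the wall},\qquad \hat\alpha-\hat\beta=\frac{\xi}{(C-j)a}\text{ on the edge}.
\]
Integration along characteristics reduces this to prescribing $\ell-\ell_-$ for $\ell(s)=\hat\alpha(s,s-1)$. That equation is solvable because $\mu>\eps$. Set
\[
\dot t=A\hat\alpha+B\hat\beta,\qquad \dot y=CA\hat\alpha-CB\hat\beta,
\]
and move the point $(t,y)(\alpha,\beta)$ by $r(\dot t,\dot y)$.

The first two conditions say that the coordinate lines are then characteristics of $(v,u)+r(\dot v,\dot u)$, up to $O(r^2)$. The last two say that $\dot y=0$ on the wall and $\dot y-j\dot t=\xi$ on the edge. To first order in $r$, the Riemann invariants $h-u$ and $h+u$ of the deformed flow thus depend only on $\alpha$ and only on $\beta$, respectively. They agree on the wall, so they have the form $(c+r\dot c)(\alpha)$ and $(c+r\dot c)(\beta)$. Moreover $(\dot t_\alpha,\dot t_\beta)$ solves the linearization of \eqref{eq:AB}, with $\dot a=\dot t_\alpha$ on the edge. The linearized jump conditions now give $\mathcal L_{\mu-\eps}(\dot c,\dot a)=0$.

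If $(\dot c,\dot a)=0$, then $\dot t=\dot y=0$. This forces $\hat\alpha=\hat\beta=0$, then $(\dot v,\dot u)=0$, and finally $Q=0$, a contradiction.
\end{proof}

\noindent\underline{\textbf{Step 3: Exact solutions}}

\smallskip
By Lemmas \ref{lem:fredholm} and \ref{lem:kernel}, the set $\Sigma=\{w>0:\ker\mathcal L_w\ne0\}$ is nonempty and bounded. Choose $z\in\Sigma$ with $2z>\sup\Sigma$, and a nonzero $\Xi_1\in\ker\mathcal L_z$. By Lemma \ref{lem:fredholm}, the operators $\mathcal L_{kz}$ with $k\ge2$ are invertible, with a common bound.

Let $\mathcal A$ be the space of series $\sum_{k\ge0}f_k$ with $f_k\in X_{kz}$ and $\sum\|f_k\|<\infty$. Define $\mathcal A^1$ likewise from the spaces $X^1_{kz}$. Both are Banach algebras, and their elements sum to continuous, respectively $C^1$, functions on $s\le0$.

We claim that the left side of \eqref{eq:N} defines an analytic map $\Psi$ from a neighborhood of the background in $\mathcal A^1\times e^{\eps s}\mathcal A$ into the same space. There are three points to check.
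\begin{itemize}
\item Delays are contractions of $\mathcal A$, and the background $c$ is small in $\mathcal A^1$. So the Neumann series for \eqref{eq:AB} converges, and $b\in e^{\eps s}\mathcal A$ is analytic in $(c,a)$.
\item Since $\eps>0$, integration from $-\infty$ maps $e^{\eps s}\mathcal A$ boundedly into $e^{\eps s}\mathcal A^1$.
\item Expand $\mathcal C$ and $\mathcal J$ about the background in the variables $(\sigma,e^{-\eps s}t,e^{-\eps s}y)$. The Taylor coefficients are $L$-periodic in $s$. By analyticity and compactness of a period, their $C^1$ norms grow at most geometrically.
\end{itemize}

Write $\Psi(\text{background}+\Xi)=\mathcal L\Xi+\mathcal N(\Xi)$, where $\mathcal N$ is at least quadratic. The operator $\mathcal L$ acts on the $k$-th term of $\Xi$ as $\mathcal L_{kz}$. Exponents add under multiplication. So if $\Xi$ has no term with $k=0$, then $\mathcal N(\Xi)$ has only terms with $k\ge2$, and on these $\mathcal L$ has a bounded inverse. For small $r$, the equation
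\[
\Xi'=-\mathcal L^{-1}\mathcal N(r\Xi_1+\Xi')
\]
is a contraction on a small ball of series with $k\ge2$. We obtain solutions of \eqref{eq:N} on $s\le0$ of the form
\begin{equation}\label{eq:family}
(c^r,a^r)=(c,a)+r\Xi_1+\Xi',\qquad \|\Xi'\|=O(r^2).
\end{equation}

\medskip
\noindent\underline{\textbf{Step 4: Proof of Theorem \ref{thm:main}}}

\smallskip
For small $r$, the functions $A^r$ and $B^r$ are positive and comparable to $e^{\eps\alpha}$. The edge $(T^r,Y^r)$ stays in the conical neighborhood of Proposition \ref{prop:background}(iii), and $v<v_+$ along it. For $t\le T^r(0)$, use the layer to the left of the edge and the incoming flow to its right, and reflect in $y=0$. The reflection is $C^1$, because $u=0$ on the wall forces $v_y=0$ there.

This gives a solution of \eqref{eq:p} with two Lax shocks and with values in a fixed compact set. As $t\to0$, it converges at each $y\ne0$ to the initial value of the incoming flow, which does not depend on $r$. In the layer, its gradient is bounded by a multiple of $e^{-\eps\alpha}$, hence of $1/t$. Outside the layer, dilation invariance bounds the gradient by a multiple of $1/|y|$.

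Suppose the solutions for $r$ and $r'$ agree for small $t$. Then their shocks agree, so $T^r=T^{r'}\circ\chi$ near $s=-\infty$ for an increasing function $\chi$. Following a characteristic from the shock to the wall and back gives $\chi(s+1)=\chi(s)+1$. On the other hand, $T^r/T$ and $T^{r'}/T$ tend to $1$ as $s\to-\infty$, and $T'/T$ is bounded below. So $\chi(s)-s\to0$, and $\chi$ is the identity. It follows that $c^r=c^{r'}$ near $-\infty$, and then $a^r=a^{r'}$ by \eqref{eq:edge}. Comparing the terms with $k=1$ in \eqref{eq:family} gives $r=r'$.

We return to Eulerian coordinates through $dx=v\,dy+u\,dt$, with $x=0$ on the wall. At $t=0$ this change of variables is independent of $r$, is analytic for $y\neq0$, and commutes with dilation by $\lambda$. Distinct solutions remain distinct, since $y=\int_0^x\rho$.

Finally, let $\bar v=\gamma/\zeta^2$. Equation \eqref{eq:euler} is invariant under multiplying $\rho$ by $\bar v$, multiplying $u$ by $\bar v^{(\gamma-1)/2}$, and dividing $t$ by $\bar v^{(\gamma-1)/2}$. After this scaling, Proposition \ref{prop:background}(iii) bounds the left side of \eqref{eq:close} by $K\eta+o(1)$, where $K=K(\gamma)$ and
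\[
M=\bar v^{(\gamma-1)/2}\big(1/\zeta-h(\bar v)\big).
\]
We choose $\eta$ small in terms of $\delta$. The number $M$ is continuous in $\zeta$ and tends to infinity as $\zeta\to0$, so every large value occurs. Dilating by a power of $\lambda$ preserves the data and makes the time interval contain $[0,1]$. Rescaling the parameter $r$ completes the proof. \qed

\section{Appendix}

For completeness we include the following consequence of an identity of Lax \cite{Lax}.

\begin{lemma}\label{lem:entropy}
Every two-shock solution is an entropy solution.
\end{lemma}

\begin{proof}
Entropy is conserved where the solution is $C^1$. By reflection, it suffices to consider a 2-shock. Write $\mathbf U=(\rho,\rho u)$, and let $\mathbf F$ be the flux of \eqref{eq:euler}. Fix the state $\mathbf U_+$ ahead, and let $\mathbf U(\tau)$ run along the Lax shock curve from $\mathbf U(0)=\mathbf U_+$, with $v$ decreasing. The speed $\sigma=u_++jv_+$ is increasing in $\tau$, because $j^2=(p-p_+)/(v_+-v)$ and $p$ is convex in $v$.

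The entropy production is
\[
\mathcal D=\sigma\big(\mathcal E(\mathbf U)-\mathcal E(\mathbf U_+)\big)-\big(\mathcal Q(\mathbf U)-\mathcal Q(\mathbf U_+)\big).
\]
Differentiating the Rankine--Hugoniot condition gives $(D\mathbf F-\sigma)\mathbf U'=\sigma'(\mathbf U-\mathbf U_+)$. Therefore, by convexity of $\mathcal E$,
\[
\mathcal D'=-\sigma'\big(\mathcal E(\mathbf U_+)-\mathcal E(\mathbf U)-\nabla\mathcal E(\mathbf U)\cdot(\mathbf U_+-\mathbf U)\big)\le0 .
\]
Since $\mathcal D(0)=0$, we have $\mathcal D\le0$. The inequality extends to $t=0$ because the data are attained in $L^1_{loc}$.
\end{proof}

\end{document}
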